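# A Polynomial Bound for Rational and Elliptic Curves on Smooth Surfaces in Projective 3-Space

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

The purpose of this paper is to bound the curves of small genus on an arbitrary smooth complex surface $X\subset\mathbb P^3$ of large degree $d$. Lang [La86] conjectured that a surface of general type has only finitely many rational and elliptic curves. The effective form of the problem, studied by Lu and Miyaoka [LM95], asks for bounds in terms of the numerical invariants of the surface. For lines the answer is classical. There are at most $(d-2)(11d-6)$ of them by Segre [Se43], and at most $11d^2-30d+18$ by Bauer and Rams [BR23], while the Fermat surface contains $3d^2$.

Curves of unrestricted degree are much harder to control. Bogomolov [Bo77] proved finiteness when $c_1^2>c_2$. Under the same hypothesis, Miyaoka [Mi08] bounded the canonical degree of a curve explicitly in terms of its genus and the Chern numbers. These results never apply to $X$, since $c_2-c_1^2=d(4d-10)$. Xie and Zhao [XZ26] showed that a *general* surface of degree at least 18 has no rational or elliptic curve. Very recently Guo, Hou and Xie [GHX26] deduced finiteness on every surface of general type from OpenAI's work on Vojta's conjecture, together with degree bounds that are uniform on a Zariski open part of a given family. To our knowledge, no estimate has been given for the growth of such bounds with $d$.

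We prove here a bound that is polynomial in $d$, with no assumption of genericity and none on the Picard group. Some terminology is needed. Let $H$ be the hyperplane class, $K=(d-4)H$ and $\Omega=T_X^*$. A nonzero section $\sigma$ of $S^m\Omega\otimes\mathcal O(G)$ defines a *multi-foliation*, whose *leaves* are the curves on which $\sigma$ pulls back to zero. We write $E_m$ for the bundle of invariant 2-jet differentials of weight $m$ [Dem97]. Its local sections are the weighted homogeneous polynomials in
$$f_1',\qquad f_2',\qquad W=f_1'f_2''-f_2'f_1'',$$
which have weights $1,1,3$. A section is *primitive* if it does not vanish identically along any curve. A *meromorphic projective connection* is a primitive section $P=\beta W+\alpha$ of $E_3\otimes\mathcal O(B-K)$ with $\beta\neq0$. Here $B=\operatorname{div}\beta$ is its polar divisor, and the solutions of $P=0$ are its *geodesics*.

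**Definition.** *Fix an integer $\nu\ge1$. An integral curve $C\subset X$ of geometric genus $g$ is* exceptional *if $2g-2<\nu\deg C$. We denote by $p(X)$ the least degree of the polar divisor of a meromorphic projective connection on $X$.*

A general projection to $\mathbb P^2$ shows that $p(X)\le d(d-1)$.

**Main Theorem.** *There are constants $A$ and $d_0$, depending only on $\nu$, such that every smooth surface $X\subset\mathbb P^3$ of degree $d\ge d_0$ satisfies*
$$\sum_{C\ \mathrm{exceptional}}\deg C\ \le\ \frac{A\,d^6}{\max(d,p(X))^2}\ \le\ A\,d^4 .$$

The plan is to place the exceptional curves among the leaves of a few multi-foliations of controlled degree. For this we use the technique of Demailly and El Goul [DEG00], in which Riemann–Roch is applied to each irreducible factor of a 2-jet differential. An intersection inequality on $P(T_X)$ replaces their assumption on the Picard group. Only one kind of factor escapes the method, namely a projective connection whose polar divisor has degree $O(d)$. Such connections do exist, for instance on the Fermat surface [Na89]. The theorem thus rests on two results.

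**Proposition 1.** *Let $\sigma$ be a nonzero section of $S^m\Omega\otimes\mathcal O(G)$, with $1\le m=O(d)$ and $G\cdot H=O(d^2)$. Its exceptional leaves have total degree $O(m^2d^2)$.*

**Proposition 2.** *Let $P$ be a meromorphic projective connection whose polar divisor has degree $O(d)$. The exceptional curves annihilated by $P$ have total degree $O(d^3)$.*

Proposition 1 is a quantitative form of the use of [LM95] made in [XZ26]. Proposition 2 is the main new point. We show that $P$ comes from a flat connection of bounded degree on $\mathbb P^3$. Since $d$ is large, this connection must be irregular or have a large exponent somewhere. That forces the geodesics to cross its polar divisor in very special directions.

**Corollary 1.** *There is an absolute constant $A$ such that, for $d$ large, the rational and elliptic curves on any smooth surface of degree $d$ have total degree at most $Ad^4$. In particular there are at most $Ad^4$ of them.*

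**Corollary 2.** *On such a surface every integral curve satisfies $\deg C\le\max(2g-2,\,Ad^4)$. If the surface has no rational or elliptic curve, it is algebraically hyperbolic, with $2g-2\ge 2\deg C/(Ad^4)$.*

The Fermat surface shows that the exponent 4 cannot be lowered below 2. The Main Theorem gives the exponent 2 when $p(X)\ge\varepsilon d^2$ for a fixed $\varepsilon>0$. We do not know whether it holds for all surfaces, and we do not compute $A$ or $d_0$.

Throughout, $d$ is large. Implied constants depend only on $\nu$ and on the constants implied in the hypotheses, unless stated otherwise. Bounds on total degrees are proved for every finite subfamily.

## 1. Symmetric differentials and 2-jets

We have $K^2=d(d-4)^2$ and $c_2=d(d^2-4d+6)$. Let $X_1=P(T_X)$ be the bundle of tangent lines and $u$ the class of $\mathcal O_{X_1}(1)$. For divisors $G,G'$ on $X$,
$$u^3=K^2-c_2,\qquad u^2\cdot G=K\cdot G,\qquad u\cdot G\cdot G'=G\cdot G',\qquad K_{X_1}=2K-2u .$$
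The bundle $\Omega(2)\simeq T_X(d-2)$ is globally generated, so $\xi=u+2H$ is nef.

**1.1. Lemma.** *If $S^k\Omega\otimes\mathcal O(G)$ has a nonzero section, then $G\cdot H\ge2k$.*

*Proof.* We have $0\le\xi^2\cdot(ku+G)=d\,(G\cdot H-2k)$. ∎

Let $F$ be the equation of $X$, and put $\mathcal T=\{(x,v)\in\mathbb C^4\times\mathbb C^4:F(x)=dF_x(v)=0\}$.

**1.2. Lemma.**

(a) *$\mathcal T$ is irreducible, and its ideal is generated by $F$ and $dF(v)$. Hence no nonzero polynomial of degree $<d-1$ in $x$ vanishes on $\mathcal T$. In particular $H^0(\mathbb P^3,S^m\Omega_{\mathbb P^3}(3m))$ injects into $H^0(X,S^m\Omega(3m))$ if $2m<d-1$.*

(b) *The partial derivatives of $F$ satisfy no nontrivial linear relation with coefficients of degree $<d-1$.*

*Proof.* The complete intersection $\mathcal T$ is smooth and connected outside $\{x=0\}$, which has codimension 2 in it. The partial derivatives form a regular sequence. ∎

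A change of coordinates on $X$ multiplies $W$ by the Jacobian and adds a cubic form in $f'$. The degree in $W$ therefore filters $E_m$, with graded pieces $S^{m-3j}\Omega\otimes K^j$ for $0\le j\le m/3$.

A section of $E_m(-\nu mH)$ restricts on the normalization of a curve $C$ to a section of a line bundle of degree $m(2g-2-\nu\deg C)$. It thus annihilates every exceptional curve.

## 2. Exceptional leaves of multi-foliations

For a reduced curve $D$, let $\kappa(D)$ be the sum of the numbers $2g-2$ over its components. The following lemma is a variant of an inequality of [LM95].

**2.1. Lemma.** *Let $D$ be a reduced curve with $s$ singular points on a smooth surface $S$ of general type. Then*
$$K_S\cdot D\le2\kappa(D)+3c_2(S)-K_S^2+s .$$

*Proof.* Blow up until the reduced total transform $D'\subset S'$ has simple normal crossings. Let $m_q\ge2$ be the multiplicities of the successive reduced total transforms at the centres. Put $R=\sum(r_p-1)$, where $r_p$ is the number of branches of $D$ at the singular point $p$. Then
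$$(K_{S'}+D')\cdot K_{S'}=(K_S+D)\cdot K_S+\sum(m_q-2),\qquad (K_{S'}+D')\cdot D'=\kappa(D)+2R,$$
and the Euler number of $S\setminus D$ is $c_2(S)+\kappa(D)+R$.

The logarithmic Miyaoka–Yau inequality ([Mi84], [Lan03, Theorem 0.1]) says that $(K_{S'}+D')^2$ is at most three times this Euler number. This gives the assertion with $R-\sum(m_q-2)$ in place of $s$. Each singular point $p$ is either a node or a centre with $m_p\ge r_p$, so it contributes at most 1. ∎

**Proof of Proposition 1.** Decompose the zero divisor of $\sigma$ in $X_1$ into components $Y\sim ku+G_Y$. We have $\sum k\le m$, and $0\le G_Y\cdot H\le G\cdot H$ by Lemma 1.1. The components with $k=0$ lie over curves of total degree $O(d^2)$. It is enough to show that, for $k\ge1$, the exceptional curves whose tangent lifts lie in $Y$ have total degree $O(kmd^2)$.

The discriminant of $Y\to X$ has class $(2k-2)G_Y+k(k-1)K$, hence degree $O(k^2d^2)$. We discard its components. Let $\widetilde Y$ be a desingularization of $Y$. The remaining curves lift birationally to $\widetilde Y$, outside the ramification divisor $R$ of $\widetilde Y\to X$.

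Let $S$ be the minimal model of $\widetilde Y$, and $N$ the pull-back of $K_S$ to $\widetilde Y$. The pluricanonical systems of $X$ are free and pull back to pluricanonical forms. So $R$ contains the exceptional divisor $K_{\widetilde Y}-N$, and $N-K$ is equivalent to an effective divisor supported in $R$. Therefore $K_S^2\ge kK^2$. Moreover each of our curves $C$ has an image $C_S\subset S$, birational to $C$, with $K_S\cdot C_S\ge K\cdot C$.

We next bound the Chern numbers of $S$. The class $L=\xi+(d/m)H$ is nef, and
$$L^2\cdot Y\ge2(d/m)\,\xi\cdot H\cdot Y\ge 2kd^2(d-2)/m .$$
By adjunction, $L\cdot N\le L\cdot K_{\widetilde Y}\le L\cdot(K_{X_1}+Y)\cdot Y$. Now
$$u\cdot(K_{X_1}+Y)\cdot Y=k(k-2)(K^2-c_2)+2kK\cdot(K+G_Y)+G_Y^2,$$
$$H\cdot(K_{X_1}+Y)\cdot Y=k^2K\cdot H+(2k-2)\,G_Y\cdot H .$$
Since $K^2<c_2$, $G_Y^2\le(G_Y\cdot H)^2/d$ and $k\le m=O(d)$, we get $L\cdot N=O(kd^3)$. The Hodge index theorem gives $K_S^2=O(kmd^3)$. Noether's inequality then gives $c_2(S)\le5K_S^2+36=O(kmd^3)$.

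The contact form of $X_1$ is a section of $\Omega_{X_1}\otimes\mathcal O(u-K)$. After removal of its divisorial zeros, it induces a form $\omega\in H^0(S,\Omega_S\otimes\mathcal N)$ with isolated zeros, and
$$K_S\cdot\mathcal N\le N\cdot(u-K)\le N\cdot L=O(kd^3).$$
By Bogomolov's theorem [Bo79], the subsheaf $\mathcal N^{-1}\subset\Omega_S$ is not big. So either $\mathcal N^2\le0$, or $\mathcal N$ is big and $\mathcal N^2\le(K_S\cdot\mathcal N)^2/K_S^2=O(kd^3)$. The number of zeros of $\omega$ is thus at most
$$c_2(S)+K_S\cdot\mathcal N+\mathcal N^2=O(kmd^3).$$

Let $D$ be a finite union of our curves. Its image in $S$ is invariant under $\omega$, hence smooth outside the zeros of $\omega$. Lemma 2.1 yields
$$(d-4)\deg D\le2\nu\deg D+O(kmd^3),$$
as required. ∎

## 3. Riemann–Roch estimates for 2-jets

**3.1. Lemma.**

(a) *$H^2(X,E_M(-\nu MH))=0$ for $M\ge6$.*

(b) *For every divisor $G$,*
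$$\chi(E_M\otimes\mathcal O(G))=S(M)+\Big(\tfrac{2}{27}M^3+O(M^2)\Big)K\cdot G+\Big(\tfrac1{12}M^2+O(M)\Big)G^2 .$$
*The two coefficients depend only on $M$ and the last one is positive. Moreover*
$$S(M)=\frac{13K^2-9c_2}{648}M^4+s_3M^3+O(M^2d^3),$$
*with $s_3=O(d^3)$ independent of $M$.*

*Proof.* Let $k+3j=M$. The group $H^2(S^k\Omega\otimes K^j(-\nu MH))$ is dual to $H^0(S^k\Omega\otimes K^{1-j-k}(\nu MH))$. The latter vanishes by Lemma 1.1, since $j+k\ge M/3$. This proves (a).

For (b), put $\Lambda=G+(j+k/2)K$. Riemann–Roch gives
$$\chi(S^k\Omega\otimes K^j\otimes\mathcal O(G))=(k+1)\Big(\chi(\mathcal O_X)+\tfrac12\Lambda\cdot(\Lambda-K)+\tfrac1{24}k(k+2)(K^2-4c_2)\Big).$$
We sum over $k+3j=M$ and find the leading terms by integration. The summand has degree 2 in $j$, so the part of the sum that depends on $M\bmod3$ has degree at most 2 in $M$. ∎

Call a section of $E_m\otimes\mathcal O(-T)$ *irreducible* if it is primitive and irreducible as a polynomial over $\mathbb C(X)$.

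**3.2. Proposition.** *Let $P\in H^0(E_m\otimes\mathcal O(-T))$ be irreducible, of degree $a\ge1$ in $W$, with $m=O(1)$ and $|T\cdot H|=O(d^2)$. Put*
$$\rho=m(13K^2-9c_2)-12K\cdot T .$$
*Assume that $\rho/d^2$ exceeds a suitable constant. Then, for some $M=O(d^3/\rho)$, the exceptional curves annihilated by $P$ are leaves of a nonzero section of $S^r\Omega\otimes\mathcal O(G)$, with*
$$1\le r=O(M),\qquad G\cdot H\le M\,(aK-T)\cdot H .$$

*Proof.* Define a sheaf $\mathcal Q$ by the exact sequence
$$0\to E_{M-m}(T-\nu MH)\xrightarrow{\ P\ }E_M(-\nu MH)\to\mathcal Q\to0 .$$
It is torsion free by Gauss's lemma, and $H^2(\mathcal Q)=0$ by Lemma 3.1(a). The Hodge index theorem gives $T^2\le O(d^3)$, so Lemma 3.1(b) yields
$$h^0(\mathcal Q)\ge\chi(\mathcal Q)\ge\frac{\rho M^3}{162}-O(M^3d^2+M^2d^3).$$
This is positive for $M=\lceil Cd^3/\rho\rceil$, with $C$ a large constant.

Let $Q$ be a nonzero section of $\mathcal Q$. Locally it is a jet differential, defined modulo $P$ and not divisible by $P$. On a curve annihilated by $P$ it defines a global twisted $M$-differential, which is zero if the curve is exceptional.

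Take the resultant of $P$ and $Q$ with respect to $W$, with formal degrees $a$ and $a'=\lfloor M/3\rfloor$. It does not depend on the representative of $Q$, and it is invariant under translations of $W$. It is therefore a global section of
$$S^{a'm+aM-3aa'}\Omega\otimes\mathcal O\big(a'(aK-T)-a\nu MH\big).$$
It is nonzero because $P$ is irreducible, and it vanishes on every curve annihilated by both $P$ and $Q$. Finally $(aK-T)\cdot H\ge0$, by Lemma 1.1 applied to the leading coefficient of $P$. ∎

## 4. Proof of the Main Theorem

Proposition 2 is assumed here and proved in §§5–7.

We have $13K^2-9c_2=4d^3+O(d^2)$. By Lemma 3.1, there is a constant $M_0$ such that $E_{M_0}(-\nu M_0H)$ has a nonzero section. This section annihilates all exceptional curves. Factor it as $s\prod P_i$, where the $P_i\in H^0(E_{m_i}\otimes\mathcal O(-T_i))$ are irreducible and $s$ is a section of $\mathcal O(\sum T_i-\nu M_0H)$.

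Let $a_i$ be the degree of $P_i$ in $W$. Its leading coefficient is a section of $S^{m_i-3a_i}\Omega\otimes\mathcal O(a_iK-T_i)$. By Lemma 1.1,
$$T_i\cdot H\le a_iK\cdot H .$$
As $\sum T_i\cdot H\ge0$, it follows that $|T_i\cdot H|=O(d^2)$ and $\deg\operatorname{div}s=O(d^2)$. There are at most $M_0$ factors. We treat each one separately and drop the index.

- **$a=0$.** Proposition 1 gives total degree $O(d^2)$.

- **$a\ge1$ and $m>3a$.** Then $\rho\ge(4m-12a)d^3-O(d^2)\ge d^3$. Proposition 3.2 applies with $M=O(1)$, and Proposition 1 gives $O(d^2)$.

- **$m=3a$ and $a\ge2$.** As in [DEG00, §4], consider the discriminant of $P$ with respect to $W$. It is a nonzero symmetric differential with values in $\mathcal O\big(a(a-1)K-(2a-2)T\big)$. Lemma 1.1 gives $T\cdot H\le\frac a2K\cdot H$. Hence $\rho\ge d^3$, and we again get $O(d^2)$.

- **$m=3$ and $a=1$.** Now $P$ is a projective connection with polar divisor $B\sim K-T$, and
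$$\rho=27(K^2-c_2)+12(d-4)\deg B .$$
Let $b$ be a large constant. If $\deg B\ge bd$, then $\rho\ge d\deg B$. Proposition 3.2 applies with $M=O(d^2/\deg B)$ and gives $G\cdot H=O(d^2)$. Proposition 1 then gives total degree $O(d^6/(\deg B)^2)$, and here $\deg B\ge\max(d,p(X))$. If $\deg B<bd$, then $p(X)<bd$, and Proposition 2 gives $O(d^3)$.

Since $p(X)\le d^2$, each of these bounds is $O\big(d^6/\max(d,p(X))^2\big)$. ∎

## 5. Projective connections with poles of small degree

Nadel [Na89] constructed connections from linear systems of differential equations satisfied by $F$. We prove a converse. Let $V$ be the trivial bundle with fibre $\mathbb C^4$ on $\mathbb P^3$. Points and curves in $\mathbb P^3$ are lifted locally to $\mathbb C^4$.

**5.1. Proposition.** *Let $P$ be a meromorphic projective connection on $X$ with $\deg B=O(d)$. There are a form $\psi$ of degree $O(1)$ and a meromorphic connection $\nabla$ on $V$ with the following properties.*

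(a) *$\nabla$ is flat. Its matrix has trace zero, denominator $\psi$, and numerators of degree $O(1)$.*

(b) *$\nabla_vx\equiv d\cdot v$ modulo $x$.*

(c) *Along a geodesic $\gamma$ not contained in $B\cup\{\psi=0\}$, the bivector $\gamma\wedge\gamma'$ spans a parallel line of $\Lambda^2V$.*

(d) *The covector $dF$ satisfies $\nabla(dF)=\frac14\tau\otimes dF$, where $\tau$ is a closed rational 1-form. The residues $\tau_j$ of $\tau$ along the irreducible factors $\psi_j$ of $\psi$ satisfy $\sum\tau_j\deg\psi_j=4(d-1)$.*

*Proof.* **Step 1. The osculating plane.** The four coordinates $w_i$ of $\gamma\wedge\gamma'\wedge\gamma''$ are sections of $E_3(3H)$. Their coefficients $s_i$ of $W$ have no common zero. Put
$$\alpha_i=\beta w_i-s_iP\in H^0(X,S^3\Omega(B+3H)).$$
Along geodesics we have $w_i=\alpha_i/\beta$.

As $P$ is primitive, some $\alpha_i$ is nonzero on any given component $D$ of $B$. Since $T_X(d-2)$ is globally generated, $\Omega$ is a subbundle of a sum of copies of $\mathcal O(d-2)$. Hence $(B+(3d-3)H)\cdot D\ge0$, and therefore $B^2\ge-O(d^2)$.

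**Step 2. Extension to all vectors of $\mathbb C^4$.** The divisor $\mathcal M=(d-1)H-B$ is big, with $\mathcal M^2\ge d(d-1)^2-O(d^2)$. Let $\mathcal M=\mathcal M_++\mathcal M_-$ be its Zariski decomposition. We have
$$(\mathcal M_+\cdot H)^2\ge d\,\mathcal M_+^2\ge d\,\mathcal M^2,$$
so $\mathcal M_-\cdot H=O(d)$. Thus $B_1=B+\lfloor\mathcal M_-\rfloor$ has degree at most $b_1d$ for a constant integer $b_1$.

On a smooth surface, $H^1(\mathcal O(-\lceil\mathcal M_+\rceil))=0$ for every nef and big $\mathbb Q$-divisor $\mathcal M_+$ [Sa84]. Here this reads $H^1(X,\mathcal O(B_1+(1-d)H))=0$.

Let $U=\ker(dF:\mathcal O_X^4\to\mathcal O_X(d-1))$. Then $S^3\Omega(3)\subset S^3U^*$, and there is an exact sequence
$$0\to S^2(\mathcal O_X^4)(1-d)\to S^3(\mathcal O_X^4)\to S^3U^*\to0 .$$
So each $\alpha_i/\beta$ is the restriction of a cubic form in $v\in\mathbb C^4$ with coefficients in $H^0(X,\mathcal O(B_1))\subset\mathbb C(X)$.

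**Step 3. The coefficients have bounded degree.** We use Max Noether's theorem [Ha86]: on a smooth plane curve of degree $d$, a line bundle of degree at most $nd$, with $0\le n\le d-3$, has at most $\binom{n+2}2$ independent sections. Restricting repeatedly to a plane section of $X$, we get
$$h^0(X,B_1+cH)\le\sum_{n=0}^{b_1+c}\binom{n+2}2=\binom{b_1+c+3}3<2\binom{c+3}3$$
for a large constant $c$. For $\varphi\in H^0(\mathcal O(B_1))$, the map $(g_0,g_1)\mapsto g_0\varphi-g_1$ on pairs of forms of degree $c$ therefore has a nonzero kernel. So $\varphi$ is a quotient of two such forms.

Taking a common denominator $\psi$, we find a polynomial $\mathcal A(x,v)$ of bounded degree, cubic in $v$ and with values in $\Lambda^3\mathbb C^4$, such that
$$\psi(\gamma)\,\gamma\wedge\gamma'\wedge\gamma''=\mathcal A(\gamma,\gamma')$$
along geodesics.

**Step 4. The connection.** A geodesic passes through the general point of $\mathcal T$. So $\mathcal A\wedge x$ and $\mathcal A\wedge v$ vanish on $\mathcal T$, hence identically by Lemma 1.2(a). The kernel of the generic $2\times4$ matrix is generated by the Cramer relations. Thus $\mathcal A=x\wedge v\wedge\Gamma_0$, where $\Gamma_0(x,v)$ is a polynomial vector, quadratic in $v$. Geodesics satisfy $\psi\gamma''\equiv\Gamma_0$ modulo $\gamma,\gamma'$.

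Differentiating $F(\gamma)=0$ twice shows that $\psi\operatorname{Hess}F(v,v)+dF(\Gamma_0)$ vanishes on $\mathcal T$. It is therefore of the form $\theta F+\eta\,dF(v)$, with $\theta$ quadratic and $\eta$ linear in $v$. Put $\Gamma=-\Gamma_0+(\theta/d)x+\eta v$. Polarize it in $v$ and set $\Theta(v)y=\Gamma(v,y)/\psi$. Then
$$\operatorname{Hess}F(v,y)=dF(\Theta(v)y),\qquad \gamma''+\Theta(\gamma')\gamma'\equiv0\pmod{\gamma,\gamma'} .$$

The first identity says that $dF$ is parallel for the connection on $\mathbb C^4$ with matrix $\Theta$. So $dF$ kills its curvature, which is then zero by Lemma 1.2(b). Euler's relation and the same lemma give $\Theta(x)=(d-1)\mathrm{Id}$. By symmetry, $\Theta(v)x=(d-1)v$.

The form $\tau=\operatorname{tr}\Theta$ is closed, so $\tau=\sum\tau_j\,d\psi_j/\psi_j+d\varphi$ with $\varphi\in\mathbb C[x,1/\psi]$. Contracting with the Euler field gives $\sum\tau_j\deg\psi_j=4(d-1)$.

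The matrix $\Theta-\frac14\tau\,\mathrm{Id}$ is homogeneous and is killed by the Euler field. It descends to $\mathbb P^3$ and defines $\nabla$. Properties (a)–(d) follow from the formulas above. ∎

## 6. Geodesics near the polar divisor

A *geodesic arc* will be a nonconstant germ $\gamma(t)$ in $\mathbb P^3$, not contained in $\{\psi=0\}$, along which $\gamma\wedge\gamma'$ spans a parallel line. For forms $h$ and $\Delta$, we write $e=\operatorname{ord}h(\gamma)$ and $\delta=\operatorname{ord}\Delta(\gamma)$, using a lift with $\gamma(0)\ne0$.

**6.1. Proposition.** *In the situation of 5.1, there are coprime forms $h,\Delta$ with $h$ nonconstant, integers $m,c\ge1$, and a nonzero $\sigma\in H^0(\mathbb P^3,S^m\Omega_{\mathbb P^3}(3m))$, such that*
$$\operatorname{ord}\sigma(\gamma')\ge(\nu+4)\,m\,e-c\min(e,\delta)$$
*for every geodesic arc not contained in $\{h\Delta=0\}$. The numbers $m$, $c$, $\deg h$ and $\deg\Delta$ are $O(1)$.*

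Suppose that this fails. There is then a sequence of connections $\nabla_n$ as in 5.1, of bounded degree and with $d_n\to\infty$, such that $\nabla_n$ admits no such data of size at most $n$.

Fix a nonprincipal ultrafilter on $\mathbb N$; "almost all $n$" refers to it. The ultrapower $\mathbf k$ of $\mathbb C$ is a field abstractly isomorphic to $\mathbb C$. The sequence defines a flat connection $\nabla$ on $\mathbb P^3_{\mathbf k}$, with denominator $\psi$. Conversely, by Łoś's theorem, finitely many varieties, bundles, functions and identities over $\mathbf k$ specialize to complex ones for almost all $n$, with the same degrees and intersection numbers.

We construct the data over $\mathbf k$ and check that their specializations work for almost all $n$. This will be the contradiction. In the rest of this section, implied constants may depend on objects over $\mathbf k$, but never on $n$ or on the arc.

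Choose coordinates with $x_0\nmid\psi$, and put $z_j=x_j/x_0$. The form $h$ will be an irreducible factor of $\psi$, and we may assume $\partial h/\partial z_1\neq0$. Let $\mathbb K$ be a finite extension of the function field of $\{h=0\}$, and let $s^q=h(1,z)$. The coordinates $(s,z_2,z_3)$ give an embedding $\mathbf k(z)\subset\mathbb K((s))$. Put
$$\mathbb L=\mathbb K(s,z_1),\qquad\mathfrak o=\mathbb L\cap\mathbb K[[s]] .$$
The field $\mathbb L$ is finite over both $\mathbf k(z)$ and $\mathbb K(s)$, and $\mathfrak o$ is dense in $\mathbb K[[s]]$.

The form $\Delta$ will be prime to $h$, and divisible by $x_0$ and by the other factors of $\psi$. Call an arc *admissible* if $e>C\delta$. We may enlarge $\Delta$ and $C$ finitely many times.

**6.2. Lemma.** *Given finitely many elements of $\mathfrak o$, one can choose $\Delta$ and $C$ so that every admissible arc has a Puiseux lift to the cover defined by $\mathbb L$ on which these elements have order $\ge-O(\delta)$.*

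*Proof.* Let $R$ be the integral closure of $\mathbf k[z]$ in the Galois closure of $\mathbb L$. Let $\mathfrak p$ be a prime of height one with $\mathfrak o\subset R_{\mathfrak p}$. Since $\operatorname{ord}z_j\ge-\delta$, any fixed element of $R$ has order $\ge-O(\delta)$ on any lift.

A power of the product of the conjugates of $\mathfrak p$ lies in $hR$. The Galois group acts on the lifts. So on a suitable lift, a fixed set of generators of $\mathfrak p$ has order $\ge e/C_1-O(\delta)$, with $C_1$ constant.

Write a given element as $a/b$, with $a,b\in R$ and $b\notin\mathfrak p$. As $R/\mathfrak p$ is finite over $\mathbf k[z]/(h)$, the ideal $bR+\mathfrak p$ contains a polynomial prime to $h$. Include this polynomial in $\Delta$. For $C$ large, this forces $\operatorname{ord}b\le O(\delta)$. ∎

In particular, a fixed element of $s^N\mathfrak o$ has order $\ge Ne/q-O(\delta)$, and a fixed unit has order $O(\delta)$. Write $\vartheta=t\,d/dt$ and $w=(1,z)\wedge(0,\vartheta z)$, so that $\operatorname{ord}w\ge-O(\delta)$.

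**6.3. Lemma.** *For suitable $h,\mathbb K,q$, there are two nonzero horizontal endomorphisms $\Pi_1,\Pi_2$ of $\Lambda^2V\otimes\mathbb K((s))$ with the following property. Fix $N$, and matrices $\Pi_i^N$ over $\mathbb L$ congruent to $\Pi_i$ modulo $s^N$. Then, on every admissible geodesic arc,*
$$\operatorname{ord}(\Pi_i^Nw)\ge Ne/q-O(\delta)\qquad\text{for }i=1\text{ or }i=2 .$$

*Proof.* By Lemma 6.2, the choice of approximations is immaterial. Since $N$ is arbitrary, we may also replace $N$ by $N-r$, with $r$ independent of $N$.

**First case: $\nabla$ is irregular along some factor $h$ of $\psi$.** We use the Hukuhara–Levelt–Turrittin theorem for integrable connections [Ke10, §2.3]. For suitable $\mathbb K$ and $q$, there is a basis over $\mathbb K((s))$ in which the connection matrix is block diagonal, with blocks $d\varphi_a\,\mathrm{Id}+\Omega_a$. The $\varphi_a\in s^{-1}\mathbb K[s^{-1}]$ are distinct. The $\Omega_a$ are combinations of $ds/s,dz_2,dz_3$ with coefficients in $\mathbb K[[s]]$.

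For $V$, the $\varphi_a$ are not all zero. Their sum with multiplicities is zero, because the trace vanishes. So the corresponding decomposition of $\Lambda^2V$ has at least two blocks. Let $\Pi_1,\Pi_2$ be the projectors onto two of them.

Approximate this basis of $\Lambda^2V$ closely by a basis over $\mathbb L$. The change of basis and its inverse have poles of order at most some $r$ independent of $N$. In the new basis the matrix keeps the same shape, with coefficients in $\mathfrak o$, up to off-diagonal terms divisible by $s^N$. Let $y=(y_a)$ be the coordinates of $w$. As $w$ spans a parallel line, there is a series $\mu$ with
$$(\mu-\vartheta\varphi_a)\,y_a=\vartheta y_a+\Omega_a(\vartheta)y_a+(\text{terms of order}\ge\operatorname{ord}y+Ne/q-O(\delta)).$$
If $\operatorname{ord}y_a\le\operatorname{ord}y+Ne/q$, it follows that $\operatorname{ord}(\mu-\vartheta\varphi_a)\ge-O(\delta)$.

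This cannot hold for both $a=1$ and $a=2$. Indeed $\varphi_1-\varphi_2$ is a unit times a negative power of $s$. Its order is at most $-e/q+O(\delta)<0$, and $\vartheta$ preserves nonzero orders. So one of $y_1,y_2$ has order greater than $\operatorname{ord}y+Ne/q$. Returning to the original basis loses at most $2re/q+O(\delta)$.

**Second case: $\nabla$ is regular along every factor of $\psi$.** Take a log resolution $Y\to\mathbb P^3$ of $\{\psi=0\}$, with boundary components $Z$. By Deligne [Del70, II.4–5], $V$ extends to a vector bundle $\mathcal V$ on $Y$ on which $\nabla$ has logarithmic poles. The residues $R_Z$ have constant eigenvalues, and they commute along the intersections. Their traces are fixed integers.

For each $n$, let $\rho_Z$ be the largest modulus of an eigenvalue of $R_Z$. Let $\rho$ be the maximum of $\rho_Z$ over the strict transforms of the factors of $\psi$. For almost all $n$ it is attained at the same component $Z_0$, which defines $h$. We make two claims.

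*(i) $\rho\to\infty$.* The covector $dF$ vanishes nowhere, so its order $o$ in $\mathcal V^*$ along $\psi_j=0$ is bounded. By 5.1(d), $o-\tau_j/4$ is an eigenvalue of the residue there. Hence $\rho\ge(d_n-1)/\deg\psi-O(1)$.

*(ii) $\rho_Z=O(\rho)$ for every $Z$.* Otherwise, put $\rho'=\max\rho_Z$. The limits of $\rho_Z/\rho'$ are then the coefficients of a nonzero effective exceptional $\mathbb R$-divisor $G$. By the negativity lemma [BCHM10, Lemma 3.6.2], some component $Z$ of $G$ is covered by curves $\ell$ with $G\cdot\ell<0$. Choose such a curve lying in no other boundary component. Then $Z\cdot\ell<0$.

Let $\lambda$ be an eigenvalue of $R_Z$ of modulus $\rho_Z$. Let $\mathcal V_\lambda\subset\mathcal V|_Z$ be its generalized eigenbundle, of rank $k$. Take a rational function $\varphi$ with a simple zero along $Z$ and no other zero or pole containing $\ell$. Then $\nabla-k\lambda\,d\varphi/\varphi$ induces a logarithmic connection on $\det\mathcal V_\lambda$ over the normalization of $\ell$. The residue theorem gives
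$$-\deg(\mathcal V_\lambda|_\ell)=k\lambda\,Z\cdot\ell+\sum_{Z'\ne Z}\sum_p(Z'\cdot\ell)_p\operatorname{tr}(R_{Z'}|\mathcal V_{\lambda,p}).$$
The left side does not depend on $n$. So $\rho_Z|Z\cdot\ell|\le\sum_{Z'\neq Z}\rho_{Z'}\,Z'\cdot\ell+O(1)$. Dividing by $\rho'$ gives $G\cdot\ell\ge0$, a contradiction.

Now let the $R_Z$ act on $\Lambda^2\mathcal V$. Since the trace of $R_{Z_0}$ is bounded, its six eigenvalues there form a set of diameter at least $\rho-O(1)$. Split them into nonempty sets $\Lambda_1,\Lambda_2$ at distance at least $\rho/6$, in the same way for almost all $n$. By (i), no difference between the two sets is an integer of $\mathbb Z\subset\mathbf k$. Thus $j+\operatorname{ad}R_{Z_0}$ is invertible on the off-diagonal blocks, for every integer $j$.

It follows that the two spectral projectors extend to horizontal projectors $\Pi_1,\Pi_2$ on the formal completion of $Y$ along the whole of $Z_0$. To see this, take local coordinates with $Z_0=\{\zeta=0\}$. Invertibility allows us to remove the off-diagonal blocks of $\nabla_{\zeta\partial_\zeta}$ order by order. It also shows that no nonzero map between the two blocks commutes with $\nabla_{\zeta\partial_\zeta}$. So the splitting is unique and, by flatness, horizontal in all directions. We take $q=1$.

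Make $\Delta$ vanish on the images of all $Z\ne Z_0$. Lift an admissible geodesic arc to $Y$, and let $e_Z$ be its orders of contact with the boundary components. Then $e_0:=e_{Z_0}=e-O(\delta)$, and the other $e_Z$ are $O(\delta)$.

Let $y$ generate the line spanned by $w$ in the pull-back of $\Lambda^2\mathcal V$, with $y(0)\neq0$. We have $\vartheta y+\Xi y=\mu y$, where $\Xi$ and $\mu$ are holomorphic and $\Xi(0)=\sum e_ZR_Z$. The vector $\Pi_iy$ is defined modulo $t^{Ne_0}$ and satisfies the same equation modulo $t^{Ne_0}$.

Suppose that it has order $o_i<Ne_0$. Its leading coefficient is then an eigenvector of $\Xi(0)$ in the image of $\Pi_i(0)$, with eigenvalue $\mu(0)-o_i$. By (ii), this eigenvalue is within $O(\delta\rho)$ of $e_0\Lambda_i$. If this happens for both values of $i$, then
$$e_0\rho/6\le Ne_0+O(\delta\rho).$$
This is impossible once $\rho>12N$ and $C$ is large. Hence $\Pi_iy\equiv0\pmod{t^{Ne_0}}$ for some $i$.

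Finally, represent $\Pi_i$ to order $N$ by regular endomorphisms on finitely many affine charts of $Y$. The bundles $\mathcal V$ and $V$ differ by at most a fixed multiple of the boundary. Returning to the standard basis therefore loses at most $re+O(\delta)$, with $r$ independent of $N$. ∎

The map $v\mapsto\Pi_i(x\wedge v)$ is not identically zero. Otherwise, differentiating and using 5.1(b) would give $\Pi_i(v'\wedge v)=0$ for all $v,v'$, so $\Pi_i=0$. A suitable row of this map, multiplied by a power of $s$, is thus a 1-form $\omega_i$ in $dz_1,dz_2,dz_3$ with coefficients in $\mathbb K[[s]]$, one of which is a unit.

We now replace these formal equations by algebraic ones. The argument is of the type used in algebraization theorems such as [Bos01]. The count of denominators is the one familiar from the theory of $G$-functions.

**6.4. Lemma.** *Let $\omega$ be one of the $\omega_i$, and let $L$ be a fixed integer. For every large $m$ there is a nonzero form $\sigma=\sum_{|I|=m}a_I(z)\,dz^I$ over $\mathbf k$, with $\deg a_I\le m$, that lies in the ideal $(\omega,s^{Lm})$ of $\mathbb K[[s]][dz_1,dz_2,dz_3]$.*

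*Proof.* Write $\omega=\sum c_j\,dz_j$, with $c_3$ a unit, say. As $\Pi_i$ is horizontal, the $\mathbb L$-span of 1 and of its entries is stable under $\partial_s$. This span has finite dimension over $\mathbb K(s)$. So each of the six series $z_j,c_j$ satisfies a linear differential equation over $\mathbb K(s)$. Its coefficients $y_l$ then obey a recurrence
$$p_0(l)\,y_l=\sum_{j=1}^{j_0}p_j(l)\,y_{l-j},\qquad p_j\in\mathbb K[l],\quad p_0\neq0 .$$

Fix a smooth projective model of the field $\mathbb K$, which has transcendence degree 2. The polar divisors of the functions $p_j(l)/p_0(l)$ have bounded degree. Hence there are effective divisors $D_0,D_1,\dots$ of bounded degree such that, for all six series, $y_l$ has poles at most $D_0+\dots+D_l$.

Put $N=Lm$. In a product of at most $2m$ of these series, the coefficients of order less than $N$ have poles at most
$$2mD_0+\sum_{j=1}^N\lfloor N/j\rfloor D_j .$$
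This divisor has degree $O(m\log m)$. So these coefficients lie in a $\mathbf k$-vector space of dimension $O(m^2\log^2m)$.

The required condition is that $\sigma(c_3dz_1,\,c_3dz_2,\,-c_1dz_1-c_2dz_2)$ vanish modulo $s^N$. It amounts to $(m+1)N\cdot O(m^2\log^2m)=o(m^5)$ linear equations. There are at least $m^5/12$ unknowns. ∎

**Proof of Proposition 6.1.** Apply Lemma 6.4 to $\omega_1$ and $\omega_2$, with $L=2(\nu+5)q$ and a common degree $m_1$. Let $\sigma=\sigma_1\sigma_2$ be the product of the two forms, and put $m=2m_1$. It is a nonzero section of $S^m\Omega_{\mathbb P^3}(3m)$.

With $N=Lm_1$, write $\sigma_i=\omega_i^N\eta_i+s^N\eta_i'$. Here $\omega_i^N$ approximates $\omega_i$ modulo $s^N$, and all coefficients lie in $\mathfrak o$. On an admissible geodesic arc, Lemmas 6.2 and 6.3 give
$$\operatorname{ord}\sigma(\vartheta z)\ge Ne/q-O(\delta)=(\nu+5)me-O(\delta).$$
Passing from $\vartheta$ to $d/dt$ loses $m\le me$. Passing to homogeneous coordinates loses $O(\delta)$. This proves the inequality for admissible arcs.

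For the other arcs we have $e\le C\delta$. The right side of the inequality is then nonpositive if $c$ is large. So the specialized data work for almost all $n$, which is the desired contradiction. ∎

## 7. Proof of Proposition 2 and of the Corollaries

It remains to deal with the term $\min(e,\delta)$.

**7.1. Lemma.** *Let $h,\Delta$ be coprime forms of degree $O(1)$, and let $L=O(1)$ be a positive integer. For some $m'=O(\sqrt d)$ there is a nonzero section $\sigma'$ of $S^{m'}\Omega(3m')$ on $X$ with local coefficients in the ideal $(h^{Lm'},\Delta^{Lm'})$.*

*Proof.* By Lemma 1.2(a), the forms $\sum_{|I|=m'}a_I\,dz^I$ with $\deg a_I\le m'$ give at least $m'^5/12$ independent sections. We count the conditions to be imposed on them.

Let $G$ be the common part of the divisors of $h$ and $\Delta$ on $X$. It is a subscheme of the curve $\{h=\Delta=0\}$, so $\deg G=O(1)$. Each component $D$ of $G$ satisfies $D^2\ge-K\cdot D-2\ge-O(d)$.

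We impose vanishing along $Lm'G$ in $O(m')$ steps, one component at a time. At each step we restrict $S^{m'}\Omega(3m')\otimes\mathcal O(-G')$ to a component $D$, where $0\le G'\le Lm'G$. As $T_X(d-2)$ is globally generated, this restriction embeds in a sum of $m'+1$ line bundles of degree at most $O(m'd)$. Each step thus imposes $O(m'^2d)$ conditions.

The residual divisors $\operatorname{div}h-G$ and $\operatorname{div}\Delta-G$ have no common component. Their intersection number is $O(d)$. The remaining conditions therefore number $(m'+1)(Lm')^2\,O(d)$.

In total there are $O(m'^3d)$ conditions. This is less than $m'^5/12$ when $m'$ is a large constant multiple of $\sqrt d$. ∎

**Proof of Proposition 2.** Take $h,\Delta,m,c,\sigma$ from Proposition 6.1. The form $\sigma$ is nonzero on $X$ by Lemma 1.2(a). Take $\sigma'$ from Lemma 7.1, with $L=c(\nu+3)$. The curves contained in $B\cup\{\psi h\Delta=0\}$ have total degree $O(d)$, and we discard them.

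Let $C$ be any other exceptional curve annihilated by $P$. Suppose that it is a leaf of neither $\sigma$ nor $\sigma'$. Put $\Sigma=\sum\min(e,\delta)$, summed over the points of its normalization. By 5.1(c) all its branches are geodesic arcs, and $\sum e\ge\deg C$. Counting the zeros of $\sigma$ on $C$ gives
$$(\nu+4)m\deg C-c\,\Sigma\le m(2g-2)+3m\deg C<(\nu+3)m\deg C,$$
so $c\,\Sigma>\deg C$. Counting the zeros of $\sigma'$ gives
$$Lm'\Sigma<(\nu+3)m'\deg C,$$
so $c\,\Sigma<\deg C$. This is a contradiction.

Hence $C$ is a leaf of $\sigma\sigma'$. This is a symmetric differential of degree $O(\sqrt d)$, twisted by $O(\sqrt d)\,H$. Proposition 1 gives total degree $O(d^3)$. ∎

**Proof of Corollary 1.** Take $\nu=1$ in the Main Theorem. Rational and elliptic curves are exceptional. ∎

**Proof of Corollary 2.** With $\nu=1$, a curve either satisfies $\deg C\le2g-2$, or is exceptional and has degree at most $Ad^4$. If there is no rational or elliptic curve, an exceptional curve has $2g-2\ge2\ge2\deg C/(Ad^4)$. The same inequality holds for the other curves, since we may assume $Ad^4\ge2$. ∎
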